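# Finiteness of factor analysis models: a signal recovery perspective

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the factor analysis model with a fixed number $L$ of factors and a growing number $p$ of variables. The finiteness problem of Drton, Sturmfels and Sullivant asks whether the model is determined by margins of bounded size. It has one form for the set of covariance matrices and one for the ideal of polynomial invariants. To our knowledge both were settled only for $L\le 2$. We settle both for every $L$. A matrix belongs to the model if and only if all its principal submatrices of order $\lfloor (L+3)^2/4\rfloor$ do, and this number cannot be lowered. The ideal of invariants is generated, for all $p$ at once, by the relabellings of finitely many polynomials. The proofs have a parallel in the analysis of noisy functional data: a signal of fixed dimension that is measured at many points can be separated from the noise by its rank alone.

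**Contents.** 1 Introduction · 2 Recovering the signal covariance · 3 Model invariants · 4 A numerical illustration · 5 Conclusion · A Appendix

## 1 Introduction

Factor analysis explains the dependence between many measurements by a few latent variables. It began with the study of test scores and is now routine for economic panels, asset returns and discretely recorded curves. We refer to Mardia et al. (1979) for the statistical theory and to Sullivant (2018) for the algebraic point of view.

In the model with $L\ge1$ factors one observes
$$Y=\mu+B\xi+\varepsilon\in\mathbb R^p .$$
The $L$ factors $\xi$ have identity covariance. The components of the noise $\varepsilon$ are uncorrelated with each other and with $\xi$. The covariance matrix $\Sigma=(\sigma_{ij})$ of $Y$ thus lies in
$$\mathcal M_{p,L}=\{BB'+\Psi:\ B\in\mathbb R^{p\times L},\ \Psi\text{ diagonal with positive diagonal}\}.$$

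Membership is hard to recognise, because the noise hides the diagonal of $BB'$. The traditional remedy is to inspect a few variables at a time. With one factor, for instance, the tetrad $\sigma_{12}\sigma_{34}-\sigma_{13}\sigma_{24}$ must vanish. A polynomial that vanishes on $\mathcal M_{p,L}$ is called an *invariant*, and the invariants form an ideal $\mathcal I_{p,L}$. Whether such local inspection suffices is the finiteness problem, which goes back to Drton et al. (2007). It has two forms.

- **(Q1)** Is there a number $h$, depending only on $L$, such that $\Sigma\in\mathcal M_{p,L}$ whenever all its principal submatrices of order $h$ lie in $\mathcal M_{h,L}$?
- **(Q2)** Is there a number $p_0$, depending only on $L$, such that $\mathcal I_{p,L}$ is generated by invariants involving at most $p_0$ indices each?

Drton and Xiao (2010) answered (Q1) for one factor, with $h=4$, and for two factors, with $h=6$. For (Q2), de Loera et al. (1995) showed that tetrads suffice when $L=1$. For $L=2$, Sullivant (2009) found a Gröbner basis, and Brouwer and Draisma (2011) proved by a computer calculation that six indices suffice. Draisma et al. (2015) proved finiteness for monomial parametrisations, which covers only one factor.

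The strongest result we know for general $L$ is due to Draisma (2010). He showed that the relabellings of finitely many invariants have the same complex zeros as the whole ideal. This does not imply that they generate the ideal. Nor does it concern the inequalities which enter (Q1).

The values $4$ and $6$ suggest the answer $2L+2$ to (Q1), the number of indices in an off-diagonal minor of order $L+1$. A small example shows that this is wrong. Take nine variables in three groups of three, with variances $14$, covariances $3$ within groups and covariances $-2$ between groups. Any eight of them follow a three-factor model, but all nine do not.

A related observation is due to Hörmann and Jammoul (2020). Curves of dimension $L$, recorded with uncorrelated noise at $p$ points, follow an $L$-factor model. They can therefore be recovered without smoothing, because $L$ stays small while $p$ grows. Every factor model can be read in this way, with the variables as sampling points and the loadings as curves without any regularity. For both questions we first recover the covariance of the signal and then argue in the noise-free model, where only a rank condition is left. Hörmann and Jammoul obtain approximate recovery under regularity assumptions. We need exact statements at all points of the model, including degenerate ones.

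Section 2 explains the recovery step and answers (Q1). Section 3 answers (Q2). We return to the example in Section 4 and conclude in Section 5. The theorems are proved in the Appendix.

## 2 Recovering the signal covariance

Write $b_i'$ for the rows of $B$ and $\Gamma=BB'$ for the signal covariance. We call a minor *off-diagonal* if its row and column sets are disjoint. Suppose that $U,V$ are disjoint $L$-sets and $\Sigma_{UV}$ is invertible. Then
$$\Gamma_{ii}=\Sigma_{iV}\Sigma_{UV}^{-1}\Sigma_{Ui},\qquad i\notin U\cup V. \tag{1}$$
This classical formula (see Anderson and Rubin, 1956) restores the diagonal from the rank alone. The next proposition needs no invertibility assumption.

**Proposition 2.1.** *Let $\Gamma$ and $\tilde\Gamma$ be real symmetric matrices that agree off the diagonal. Let $Z$ be the set of indices at which their diagonals agree, and let $n$ be the number of remaining indices. Then*
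$$n\le\operatorname{rank}\Gamma+\operatorname{rank}\tilde\Gamma-2\operatorname{rank}\Gamma_{ZZ}.$$

*Proof.* The symmetric matrix $\Gamma_{ZZ}$ has an invertible principal submatrix of order $r=\operatorname{rank}\Gamma_{ZZ}$. Its Schur complements in $\Gamma$ and $\tilde\Gamma$ have ranks $\operatorname{rank}\Gamma-r$ and $\operatorname{rank}\tilde\Gamma-r$. Their difference is diagonal with $n$ nonzero entries. ∎

In particular, two signal covariances for the same $\Sigma$ differ at no more than $2L$ sampling points, however large $p$ is.

### 2.1 Checking the model on small margins

Put
$$h(L)=\lfloor (L+3)^2/4\rfloor .$$

**Theorem 1.** *Let $p\ge h(L)$. A symmetric $p\times p$ matrix belongs to $\mathcal M_{p,L}$ if and only if all its principal submatrices of order $h(L)$ belong to $\mathcal M_{h(L),L}$. For every $p\ge h(L)$ the statement fails with $h(L)-1$ in place of $h(L)$, even for positive definite matrices. Both assertions remain true if noise variances are allowed to be zero.*

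The first values of $h$ are $4,6,9,12,16$. The theorem thus contains the two results of Drton and Xiao (2010), and it shows that $2L+2$ is too small for every $L\ge3$. The proof uses the set function $|Z|-2\operatorname{rank}(Z)$, familiar from the matroid partition theorem of Edmonds (1965).

### 2.2 Passing to the full curve

Since $h(L)$ does not depend on $p$, the criterion extends to a continuum of sampling points.

**Corollary 1.** *A covariance kernel $K$ on an arbitrary set has a representation*
$$K(s,s')=\sum_{\ell=1}^L\varphi_\ell(s)\varphi_\ell(s')+\psi(s)\mathbf 1\{s=s'\},\qquad \psi\ge0,$$
*if and only if it has one on every subset of at most $h(L)$ points.*

Procedures for finding the dimension of noisy curves, such as that of Chakraborty and Panaretos (2022), assume that the eigenfunctions are nondegenerate on the grid. Corollary 1 is a statement about the population covariance only, but it needs no such assumption.

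## 3 Model invariants

**Theorem 2.** *For every $L$ there are numbers $p_0$ and $D$ such that, for all $p$, the ideal $\mathcal I_{p,L}$ is generated by invariants of degree at most $D$ which involve at most $p_0$ indices each.*

Hence for $p\ge p_0$ the relabellings of one finite generating set of $\mathcal I_{p_0,L}$ generate $\mathcal I_{p,L}$. The theorem is a special case of the following result.

**Theorem 3.** *Let $R$ be the real polynomial ring in variables $y_{ij}=y_{ji}$, where $i\ne j$ range over a countably infinite set. Suppose that an ideal of $R$ is stable under permutations of the indices and contains all off-diagonal minors of order $L+1$. Then it is generated by the relabellings of finitely many polynomials.*

The assumption on the minors cannot be dropped, as the ideal generated by all cycles $y_{12}y_{23}\cdots y_{n1}$ shows.

The proof is an induction on $L$, which controls generators and all higher relations together.

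**Core argument:**

1. Adjoin the unknown signal variances $z_i$ as new variables. In this noise-free model, finiteness follows from classical invariant theory.
2. A diagonal matrix of rank $L$ has at most $L$ nonzero entries. Consequently the relations still involve boundedly many indices when the $z_i$ are no longer allowed as coefficients.
3. By (1), an off-diagonal minor of order $L$ which avoids $i$ turns $z_i$ into an observable quantity. The difference between the noise-free and the noisy model therefore falls under the induction hypothesis.

**Remark 1.** Several ingredients have earlier sources. Lemma 2 below is a graded variant of a theorem of Cohen (1967); see also Aschenbrenner and Hillar (2007), Hillar and Sullivant (2012) and Nagel and Römer (2019). Draisma (2010) uses averaging over a group and induction on the order of off-diagonal minors. Carrying all Tor modules through such an argument is modelled on Nagpal et al. (2016). The new part is the passage from the noise-free to the noisy model in items 2 and 3.

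## 4 A numerical illustration

Consider the nine variables of the Introduction and delete one from the first group. Give the two remaining members of that group the loadings $(-2\sqrt2,\,0,\,\pm\sqrt5)$. Give all members of the second group the loading $(1,\sqrt5,0)/\sqrt2$, and all members of the third the loading $(1,-\sqrt5,0)/\sqrt2$. The inner products are $3$ within groups and $-2$ between groups. The squared lengths are $13$ and $3$, so all noise variances are positive.

The full matrix is $11$ times the identity plus an indefinite matrix of rank three. Thus every invariant of the three-factor model vanishes on it. Nevertheless it needs four factors, by the last part of the proof of Theorem 1 (take $a=m=3$ and $\theta=2/5$, and multiply by $5$). The violation is invisible both to the invariants and to all margins of size eight.

## 5 Conclusion

Both forms of the finiteness problem have a positive answer for every number of factors. For the model itself the exact margin size is $\lfloor(L+3)^2/4\rfloor$. For the ideal of invariants our proof is not effective, and the smallest values of $p_0$ and $D$ for $L\ge3$ remain to be determined.

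## A Appendix

### A.1 Technical preliminaries

This subsection is needed only for Theorems 2 and 3. We use four classical facts.

**(F1)** Let $b_1,\dots,b_p$ be vectors of $L$ indeterminates. The ring of polynomials fixed by the simultaneous action of the orthogonal group $O(L)$ is generated by the $b_i'b_j$, $i\le j$. The relations between these are generated by the minors of order $L+1$ of a generic symmetric matrix. Likewise, the relations between the entries of a product of generic $u\times L$ and $L\times v$ matrices are generated by the minors of order $L+1$ (De Concini and Procesi, 1976).

**(F2)** The minors of a given order of a generic symmetric matrix form a Gröbner basis (Conca, 1994). If a homogeneous ideal $\mathfrak a$ of a polynomial ring $S$ has a Gröbner basis of degree at most $d$, then $\operatorname{Tor}_j^S(S/\mathfrak a,\mathbb R)$ vanishes in degrees above $jd$. This follows from upper semicontinuity and the Taylor resolution (Miller and Sturmfels, 2005).

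**(F3)** For $u\ge L$, the products of $D$ maximal minors of a generic $u\times L$ matrix span an irreducible representation of $GL_u$ (Fulton, 1997, Chapter 8).

**(F4)** Finite words over a well-quasi-ordered alphabet are well-quasi-ordered by embedding (Higman, 1952). A finite disjoint union of sets $\mathbb N_0^c$, each ordered coordinatewise, is such an alphabet.

**Degrees.** We take $\mathbb Q$ as the index set of $R$. A *degree* is a finitely supported map $\alpha:\mathbb Q\to\mathbb N_0$. Its *size* is $\sum_i\alpha_i$ and its *width* is $|\operatorname{supp}\alpha|$. With $e_i$ the unit vectors, put $\deg y_{ij}=e_i+e_j$. We say *ordinary degree* for the usual degree of a polynomial. The *support* of a homogeneous element is that of its degree.

A ring $P$ is *admissible* if it arises from $R$ by adjoining finitely many families $(w_i)_{i\in\mathbb Q}$ of variables with $\deg w_i=ce_i$, where $c\ge1$ depends only on the family.

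For finite $F\subset\mathbb Q$, let $G_F$ be the group of increasing bijections of $\mathbb Q$ which fix $F$ pointwise. It acts by relabelling. Any increasing map on a finite superset of $F$ which fixes $F$ extends to an element of $G_F$. So the degrees of bounded size form finitely many orbits. We write $\beta\le\alpha$ for the coordinatewise order. We write $\beta\prec\alpha$ if $\beta_i<\alpha_i$ at the largest index where they differ. This is a $G_F$-invariant total order.

**Modules.** An *$F$-module* over $P$ is a graded module $M=\bigoplus_\alpha M_\alpha$ with finite-dimensional pieces and a linear action of $G_F$ such that
$$g(fm)=g(f)g(m),\qquad gM_\alpha=M_{g\alpha},\qquad g|_{M_\alpha}=\mathrm{id}\ \text{ whenever } g\alpha=\alpha .$$
Submodules and maps respect the grading and the action unless stated otherwise.

We call $M$ *finite* if it is generated in degrees of bounded size, or equivalently by finitely many orbits of homogeneous elements. A finite module is a quotient of a *finite free* one. By this we mean a finite direct sum of modules with a basis $(v_\beta)$, where $\beta$ runs through one orbit, $\deg v_\beta=\beta$ and $gv_\beta=v_{g\beta}$.

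Put $H_j(M)=\operatorname{Tor}_j^P(M,\mathbb R)$. It is computed by the Koszul complex, whose part of degree $\alpha$ involves only the $M_\beta$ with $\beta\le\alpha$. We call $M$ *narrow over $P$* if, for each $j$, the degrees occurring in $H_j(M)$ have bounded width. A narrow module need not be finite. If a quotient ring of $P$ is narrow, so is every finite free module over that ring, since it is a direct sum of shifts by degrees of bounded width.

### A.2 Proofs

**Proof of Theorem 1.** A *signal matrix on $E\subset\{1,\dots,p\}$* is a positive semidefinite matrix $\Gamma$ indexed by $E$, of rank at most $L$, with $\Gamma_{ij}=\sigma_{ij}$ for $i\ne j$ and $\Gamma_{ii}<\sigma_{ii}$. One exists exactly when $\Sigma_{EE}$ belongs to the model. Necessity is clear. For sufficiency we pass to a minimal principal submatrix outside the model. So let $p\ge2$, and suppose that there is a signal matrix on every proper subset but none on the whole set. We must show that $p\le(L+3)^2/4$.

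Fix a signal matrix $\Gamma$ on $N=\{2,\dots,p\}$ and form the $(p-1)\times p$ matrix $A=(\Sigma_{N1},\Gamma)$. For $Z\subset N$ let $r(Z)$ be the rank of the rows of $A$ indexed by $Z$. Call $Z$ *closed* if no other row lies in their span. Put
$$\rho=r(N)\le L+1,\qquad g(Z)=|Z|-2r(Z),\qquad \gamma=p-1-\rho-L .$$

*Step 1: for each $j\in N$ there is a closed set $Z_j$ with $j\notin Z_j$ and $g(Z_j)\ge\gamma$.*

Take a signal matrix $\Gamma^j$ on $\{1,\dots,p\}\setminus\{j\}$ and let
$$Z=\{i\in N\setminus\{j\}:\Gamma^j_{ii}=\Gamma_{ii}\}.$$
The rows of $A$ and $\Gamma^j$ indexed by $Z$ agree outside column $j$. Since $\Gamma$ and $\Gamma^j$ are positive semidefinite, every column of these rows of $A$ lies in the range of $\Gamma_{ZZ}$. Hence $r(Z)=\operatorname{rank}\Gamma_{ZZ}$.

Suppose that row $j$ of $A$ is a combination $\sum_{l\in Z}c_lA_{l\cdot}$. Write $\Gamma^j$ as the Gram matrix of vectors $b_i\in\mathbb R^L$, $i\ne j$, and define $b_j=\sum_{l\in Z} c_lb_l$. Then
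$$b_j'b_i=\sum_lc_lA_{li}=\sigma_{ji}\quad(i\ne j),\qquad b_j'b_j=\sum_lc_l\sigma_{lj}=\Gamma_{jj}<\sigma_{jj}.$$
This gives a signal matrix on the whole set, a contradiction. So row $j$ is not in the span of the rows indexed by $Z$.

Next we claim that
$$p-2-|Z|\le\rho-1+L-2r(Z). \tag{2}$$
If $\operatorname{rank}\Gamma=\rho-1$, apply Proposition 2.1 to $\Gamma$ and $\Gamma^j$ on $N\setminus\{j\}$. Otherwise $\operatorname{rank}\Gamma=\rho$, and $\Sigma_{N1}$ lies in the range of $\Gamma$. Then $\Gamma$ extends to a positive semidefinite $p\times p$ matrix $\tilde\Gamma$ of rank $\rho\le L$ which agrees with $\Sigma$ off the diagonal. It is not a signal matrix, so $\tilde\Gamma_{11}\ge\sigma_{11}>\Gamma^j_{11}$. On $\{1,\dots,p\}\setminus\{j\}$ the diagonals of $\tilde\Gamma$ and $\Gamma^j$ therefore differ in $p-1-|Z|$ places, and Proposition 2.1 again gives (2).

Inequality (2) says that $g(Z)\ge\gamma$. We let $Z_j$ index all rows in the span of those indexed by $Z$.

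*Step 2: counting.*

Let $Z^*$ maximise $g$ over all subsets of $N$. This set is closed. Put $r^*=r(Z^*)$ and $x=g(Z^*)-\gamma\ge0$. Since rank is submodular, every $S\subset N$ satisfies
$$g(S\cap Z_j)\ge g(S)+g(Z_j)-g(S\cup Z_j)\ge g(S)-x .$$
If $S$ is closed and $j\in S$, then $S\cap Z_j$ is closed and has smaller rank. Starting from $Z^*$, we thus reach the empty set after at most $r^*$ such intersections. Hence $\gamma+x\le r^*x$, that is,
$$\gamma\le(r^*-1)x .$$
At least $\rho-r^*$ indices of $N$ lie outside $Z^*$, so
$$p-1\ge(\gamma+x+2r^*)+\rho-r^*=p-1-L+x+r^* .$$
Thus $x+r^*\le L$. It follows that $\gamma\le(L-1)^2/4$, where for $r^*=0$ we use $\gamma\le0$. Finally,
$$p=\gamma+1+\rho+L\le\frac{(L-1)^2}4+2L+2=\frac{(L+3)^2}4 .$$

*Step 3: sharpness.*

Choose integers $a,m\ge2$ with $a+m=L+3$ and $am=h(L)$. Choose $\theta$ with $1/a<\theta<1/(a-1)$. Let $C$ be the $a\times a$ matrix with diagonal entries $1-\theta$ and other entries $-\theta$. It is invertible and has a negative eigenvalue, while its proper principal submatrices are positive definite.

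Repeat each row and column of $C$ $m$ times. This gives a matrix $\Gamma^0$ of rank $a$, whose indices form $a$ groups. Let $\Sigma$ be $\Gamma^0$ plus a large multiple of the identity.

Suppose that $\Gamma$ is a signal matrix on the whole set. Let $Z$ be the set where its diagonal agrees with that of $\Gamma^0$, and let $s$ be the number of groups disjoint from $Z$. Then $s\ge1$, since $C$ cannot be a principal submatrix of $\Gamma$. Also $\operatorname{rank}\Gamma_{ZZ}=a-s$. Proposition 2.1 yields $sm\le a+\operatorname{rank}\Gamma-2(a-s)$. So
$$\operatorname{rank}\Gamma\ge a+s(m-2)\ge L+1,$$
a contradiction.

Now delete one index, say from the first group. Choose a basis $u_2,\dots,u_a$ of $\mathbb R^{a-1}$ whose Gram matrix is $C$ without its first row and column. Choose $u$ with $u'u_k=-\theta$ for all $k$. As $C$ is not positive semidefinite, $\kappa=u'u-(1-\theta)$ is positive. Take $m-1$ vectors $w_i\in\mathbb R^{m-2}$ with pairwise inner products $-\kappa$, namely the vertices of a centred regular simplex, or the zero vector if $m=2$.

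Assign the loadings $(u,w_i)$ to the first group and $(u_k,0)$ to group $k$. They lie in $\mathbb R^L$ and give a signal matrix once the diagonal of $\Sigma$ is large. For $p>h(L)$ we append uncorrelated variables.

If zero noise variances are allowed, we require only $\Gamma_{ii}\le\sigma_{ii}$. The proof is the same, with $\tilde\Gamma_{11}>\sigma_{11}\ge\Gamma^j_{11}$ in Step 1. ∎

**Proof of Corollary 1.** We seek vectors $b(s)\in\mathbb R^L$ with $|b(s)|^2\le K(s,s)$ and $b(s)'b(s')=K(s,s')$ for $s\ne s'$. The equations define closed subsets of a product of compact balls. By Theorem 1 any finitely many of them intersect. By Tychonoff's theorem all of them do. The converse is trivial. ∎

For the remaining theorems we need five lemmas.

**Lemma 1.**

*(a) If two modules in a short exact sequence are narrow, so is the third. A module with a left resolution by narrow modules is narrow.*

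*(b) A narrow submodule of a finite module is finite. A finite narrow module has a resolution by finite free modules.*

*(c) Let $M$ have a filtration by graded submodules, not necessarily $G_F$-stable. Suppose that, for each $\alpha$, it runs from $0$ to $M$ in finitely many steps in the degrees $\le\alpha$. Then every degree occurring in $H_j(M)$ occurs in $H_j$ of a successive quotient.*

*Proof.* Parts (a) and (c) follow from the long exact sequence of Tor, one degree at a time. In particular, for a resolution $C_\bullet\to M$, each degree of $H_j(M)$ occurs in some $H_{j-n}(C_n)$ with $0\le n\le j$.

For (b), the submodule $N$ is generated in the degrees of $H_0(N)$, which have width at most some $w$. Let $E$ consist of $F$ and of $w$ points from each interval into which $F$ divides $\mathbb Q$. Each of these degrees has a translate supported in $E$. The part of $N$ supported in $E$ is a submodule of a finitely generated module over a polynomial ring in finitely many variables. By Hilbert's basis theorem it is finitely generated, so $N$ is finite.

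For the last claim, map a finite free module onto the given module. The kernel is narrow by (a), hence finite, and we iterate. ∎

**Lemma 2.** *Let $W$ be a polynomial ring in finitely many variables of nonzero degree supported in $F$, and in finitely many families $(w_i)_{i\notin F}$. Assume $\deg w_i=ce_i+\alpha$, where $c\ge1$ and $\alpha$ depend only on the family and $\operatorname{supp}\alpha\subset F$. Then every submodule of a finite $F$-module over $W$ is finite.*

*Proof.* The property passes to quotients and finite direct sums. So let $N$ be a submodule of the free module on one orbit $(v_\beta)$. Order the variables first by family and then by index, treating each variable supported in $F$ as a family of its own. Order the monomials $\mu v_\beta$ first by $\beta$, using $\prec$, and then lexicographically by $\mu$. This total order is preserved by multiplication and by $G_F$.

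Encode $\mu v_\beta$ by a word with one letter for each point of $F\cup\operatorname{supp}(\mu v_\beta)$, in increasing order.

- The letter at $i\notin F$ has the label $\beta_i$ and records the exponents in $\mu$ of the variables $w_i$ of all families.
- The letter at $f\in F$ has a label reserved for $f$ and records the exponents of the variables supported in $F$.

There are finitely many labels. Letters with equal labels are compared coordinatewise, and others are incomparable. An embedding of the word of $\mu v_\beta$ into that of $\mu'v_{\beta'}$ extends to some $g\in G_F$. Since $\beta$ and $\beta'$ lie in one orbit, $g\beta=\beta'$. Moreover $g\mu$ divides $\mu'$.

By (F4), there are finitely many homogeneous elements of $N$ such that every leading monomial of $N$ is a multiple of a translate of one of theirs. Their orbits generate a submodule with the same leading monomials as $N$. Graded pieces are finite-dimensional, so this submodule is $N$. ∎

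**Lemma 3.** *For finite $E\subset\mathbb Q$ let $\mathfrak a(E)$ be homogeneous ideals of $P$ with $g\mathfrak a(E)=\mathfrak a(gE)$ for $g\in G_\emptyset$. Suppose that, for all $E$, every finite $E$-module annihilated by $\mathfrak a(E)$ is narrow. Let $M$ be a finite $F$-module with homogeneous generators $m$, each annihilated by $\mathfrak a(F\cup\operatorname{supp}m)$. Then $M$ is narrow.*

*Proof.* By Lemma 1(a) and induction on the number of orbits, we may assume that one orbit $(m_\beta)$ generates $M$, with $\deg m_\beta=\beta$. Put
$$Q_\beta=\sum_{\beta'\preceq\beta}Pm_{\beta'}\Big/\sum_{\beta'\prec\beta}Pm_{\beta'} .$$
For $E=F\cup\operatorname{supp}\beta$ this is a cyclic $E$-module annihilated by $\mathfrak a(E)$, so it is narrow. The $Q_\beta$ are translates of each other, so their width bounds are the same. For each $\alpha$ only finitely many $\beta$ satisfy $\beta\le\alpha$, and Lemma 1(c) applies. ∎

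We use two families of ideals of an admissible ring $P$.

- $\mathfrak o_k(F)$ is generated by the off-diagonal minors of order $k$ of $(y_{ij})$ with all indices outside $F$.
- $\mathfrak i_L(F)$ is generated by the polynomials in the $y_{ij}$, $i,j\notin F$, which vanish under $y_{ij}\mapsto b_i'b_j$, where $b_i\in\mathbb R^L$.

Now adjoin the signal variances $z_i$, with $\deg z_i=2e_i$. The ring $P[z]$ is again admissible. Consider the symmetric matrix indexed by $\mathbb Q\setminus F$ with diagonal entries $z_i$ and other entries $y_{ij}$. Let $\mathcal B$ be the quotient of $P[z]$ by its minors of order $L+1$ and by the $z_f$, $f\in F$. Let $\mathcal A=P/\mathfrak i_L(F)$. By (F1), $\mathcal A\subset\mathcal B$. These rings describe the noisy and the noise-free model, respectively.

**Lemma 4.** *Every submodule of a finite $F$-module over $\mathcal B$ is finite. Every finite $F$-module over $\mathcal B$ is narrow over $P[z]$.*

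*Proof.* Let $W$ arise from $P$ by replacing the variables $y_{ij}$, $i,j\notin F$, by the coordinates of vectors $b_i$, $i\notin F$, of degree $e_i$. Lemma 2 applies to $W$, and $\mathcal B=W^{O(L)}$ by (F1).

Let $N$ be a submodule of a finite free $\mathcal B$-module. In the free $W$-module on the same basis, $WN$ is finite. So $WN=WN_0$ for a finite submodule $N_0\subset N$. Write an element of $N$ as a $W$-combination of elements of $N_0$ and average over $O(L)$. This shows $N=N_0$, and the first claim follows.

On each finite index set, (F2) shows that $\operatorname{Tor}_j^{P[z]}(\mathcal B,\mathbb R)$ lives in ordinary degree at most $j(L+1)$. Its degrees thus have width at most $2j(L+1)$, so $\mathcal B$ is narrow. By the first claim every finite $\mathcal B$-module has a resolution by finite free $\mathcal B$-modules. Lemma 1(a) gives the second claim. ∎

The next lemma removes the signal variances again.

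**Lemma 5.** *Let $M$ be a finite narrow $F$-module over $P[z]$. Suppose that for all distinct $i_0,\dots,i_L\notin F$ it is annihilated by a polynomial congruent to $z_{i_0}\cdots z_{i_L}$ modulo the variables of $P$. Then $M$ is narrow over $P$.*

*Proof.* Take a resolution $C_\bullet$ of $M$ by finite free $P[z]$-modules. It is also a free resolution over $P$, so
$$\operatorname{Tor}^P_j(M,\mathbb R)=\operatorname{Tor}_j^{P[z]}(M,\mathbb R[z])$$
is a subquotient of $C_j\otimes_P\mathbb R$. By Lemma 2 it is a finite module over $\mathbb R[z]$. It is annihilated by the annihilator of $M$ and by the variables of $P$, hence by all the products $z_{i_0}\cdots z_{i_L}$. It is therefore spanned by generators of bounded width multiplied by monomials of width at most $|F|+L$. ∎

Say that an $F$-module has *level $L$* if each homogeneous element $m$ is annihilated by $\mathfrak o_{L+1}(F\cup\operatorname{supp}m)$. It is enough to check this on generators. The property passes to submodules and quotients.

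**Proposition A.1.** *For every $L\ge0$, every admissible $P$ and every $F$, each finite $F$-module of level $L$ is narrow.*

*Proof.* We use induction on $L$. By Lemma 3 it suffices, at each stage, to treat modules annihilated by $\mathfrak o_{L+1}(F)$.

For $L=0$, the ring $P/\mathfrak o_1(F)$ satisfies the assumptions of Lemma 2, and its Koszul resolution shows that it is narrow. Its finite modules thus have resolutions by narrow modules, and Lemma 1(a) applies.

Now let $L\ge1$. By the induction hypothesis and Lemma 1(a), all submodules of finite modules of level $L-1$ are narrow.

*Step 1: a finite $P$-submodule $N$ of an $F$-module over $\mathcal B$ is narrow over $P$.*

The module $M=\mathcal BN$ is finite over $\mathcal B$ and is annihilated by the principal minors of order $L+1$. By Lemmas 4 and 5 it is narrow over $P$.

Let $M^{t}$ be the sum of the modules $\mu N$ over all monomials $\mu$ in $z$ of ordinary degree at most $t$. Each $M^t$ is finite over $P$, with $M^0=N$ and $\bigcup_tM^t=M$. Put
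$$Q=\bigoplus_{t\ge1}M^t/M^{t-1}.$$
This is a finite $P[z]$-module, with $z_i$ raising $t$ by one. It is generated by the classes of $z_in$, where $i\notin F$ and $n\in N$ is homogeneous.

Let $\delta=\det y_{UV}$ be an off-diagonal minor of order $L$ avoiding $F\cup\{i\}$. The minor with rows $U\cup\{i\}$ and columns $V\cup\{i\}$ is zero in $\mathcal B$. It equals $\pm\delta z_i$ plus an element of $P$, which is the recovery formula (1). Hence $\delta z_in\in N$. So $Q$ has level $L-1$, and by induction it is narrow over $P[z]$.

A principal minor of order $L+1$ is $z_{i_0}\cdots z_{i_L}$ plus terms of lower degree in $z$. These products therefore annihilate $Q$, and $Q$ is narrow over $P$ by Lemma 5. By Lemma 1(c), $M/N$ is narrow over $P$. By Lemma 1(a), so is $N$.

We have also shown that each $M^t/M^{t-1}$, $t\ge1$, is a finite $P$-module of level $L-1$.

*Step 2: every finite $F$-module over $\mathcal A$ is narrow over $P$.*

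Write the module as $C/N$ with $C$ finite free over $\mathcal A$. Let $C_{\mathcal B}\supset C$ be the free $\mathcal B$-module on the same basis. By Lemma 4 there is a finite $P$-submodule $N_0\subset N$ with $\mathcal BN_0=\mathcal BN$. Put $N_1=C\cap\mathcal BN$, so that $N_0\subset N\subset N_1$.

Step 1 applies to $C$, to $N_0$, and to $C/N_1\subset C_{\mathcal B}/\mathcal BN$. These three modules are thus narrow. By Lemma 1, $N_1$ is narrow and hence finite.

Form the filtration $(M^t)$ of Step 1 starting from $N_0$. As $N_1\subset\mathcal BN_0$ is generated by finitely many orbits, it lies in some $M^t$. So $N/N_0$ has a finite filtration with quotients
$$(N\cap M^s)/(N\cap M^{s-1})\subset M^s/M^{s-1},\qquad 1\le s\le t .$$
These are submodules of finite modules of level $L-1$, so they are narrow. By Lemma 1(a), $N$ and $C/N$ are narrow.

*Step 3: there is an integer $r$ such that every product $\pi$ of $r$ off-diagonal minors of order $L$ with indices outside $F$ satisfies*
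$$\pi\cdot\mathfrak i_L(F\cup\operatorname{supp}\pi)\subset\mathfrak o_{L+1}(F). \tag{3}$$

By Step 2 for the ring $R$ and the empty set, and by Lemma 1, the ideal $\mathfrak i_L(\emptyset)$ is finite. It is thus generated in ordinary degree at most some $D\ge1$. An element of degree $\alpha$ needs only generators of degree $\le\alpha$, so the same bound holds for every $\mathfrak i_L(E)$.

Take $r=4^LD$. Put each point of $\operatorname{supp}\pi$ independently into $U$ or $V$ with equal probability. A given factor of $\pi$ has its rows in $U$ and its columns in $V$ with probability $4^{-L}$. Hence we can fix a partition for which at least $D$ factors are minors of $y_{UV}$.

Let $f$ be a homogeneous generator of $\mathfrak i_L(F\cup\operatorname{supp}\pi)$, of ordinary degree $d\le D$ and with support $T$. For real matrices $s\in\mathbb R^{L\times U}$ and $t\in\mathbb R^{V\times L}$ put
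$$K=s\,y_{UV}\,t,\qquad\delta(s,t)=\det K,\qquad\Gamma=y_{TV}\,t\,\operatorname{adj}(K)\,s\,y_{UT}.$$
For distinct $i,j\in T$, the Cauchy–Binet formula gives
$$\delta(s,t)\,y_{ij}-\Gamma_{ij}=\det\begin{pmatrix}K&s\,y_{Uj}\\ y_{iV}\,t&y_{ij}\end{pmatrix}\in\mathfrak o_{L+1}(F).$$
Modulo $\mathfrak o_{L+1}(F)$, the matrix $\Gamma$ is therefore symmetric with off-diagonal entries $\delta(s,t)y_{ij}$. Its minors of order $L+1$ vanish by construction. By (F1), $f$ lies in the ideal of such minors of a generic symmetric matrix. Substituting $\Gamma$ gives $\delta(s,t)^df\in\mathfrak o_{L+1}(F)$, and hence
$$\delta(s,t)^Df\in\mathfrak o_{L+1}(F)\qquad\text{for all }s,t. \tag{4}$$

By (F1), computing modulo the minors of order $L+1$ of $y_{UV}$ amounts to writing $y_{UV}=X_1X_2$ with generic $U\times L$ and $L\times V$ matrices. Then $\delta(s,t)=\det(sX_1)\det(X_2t)$, and each minor of order $L$ is a maximal minor of $X_1$ times one of $X_2$.

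The polynomials $\det(sX_1)^D$ span a nonzero subrepresentation of the space in (F3), hence all of it. The same holds for $X_2$. So, modulo $\mathfrak o_{L+1}(F)$, any product of $D$ minors of order $L$ of $y_{UV}$ is a linear combination of the $\delta(s,t)^D$. Such a product divides $\pi$, and (4) implies (3).

*Step 4: conclusion.*

Let $M$ be finite and annihilated by $\mathfrak o_{L+1}(F)$, and write $\mathfrak o=\mathfrak o_L(F)$. For $0\le k<r$ the modules $\mathfrak o^kM/\mathfrak o^{k+1}M$ are finite of level $L-1$, hence narrow.

The finite module $\mathfrak o^rM$ is generated by elements $\pi m$, with $\pi$ as in Step 3 and $m$ homogeneous. By (3), each is annihilated by $\mathfrak i_L(F\cup\operatorname{supp}(\pi m))$. Step 2 holds for every finite set in place of $F$, so Lemma 3 with $\mathfrak a=\mathfrak i_L$ shows that $\mathfrak o^rM$ is narrow. By Lemma 1(a), $M$ is narrow. ∎

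**Proof of Theorem 3.** Identify the index set with $\mathbb Q$ and let $J$ be the given ideal. Put $P=R[w]$ with $\deg w_i=e_i$. Let $\tilde J$ be spanned by the homogeneous elements of $P$ which lie in $J$ after setting all $w_i=1$. This is a $G_\emptyset$-stable ideal containing $\mathfrak o_{L+1}(\emptyset)$.

By Proposition A.1, $P/\tilde J$ is narrow. By Lemma 1, $\tilde J$ is generated by finitely many orbits. Every element of $J$ can be made homogeneous by multiplying its terms by monomials in $w$. Setting $w_i=1$ therefore maps $\tilde J$ onto $J$, and $J$ is generated by finitely many orbits as well. ∎

**Proof of Theorem 2.** For fixed $B$ the diagonal of $BB'+\Psi$ fills an open set. Expand a polynomial in powers of the $\sigma_{ii}$. It is then an invariant exactly when all its coefficients vanish under $\sigma_{ij}\mapsto b_i'b_j$. Writing $y_{ij}$ for $\sigma_{ij}$, we see that $\mathcal I_{p,L}$ is generated by the homogeneous elements of $\mathfrak i_L(\emptyset)$ supported in $\{1,\dots,p\}$.

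By Theorem 3, $\mathfrak i_L(\emptyset)$ is generated by finitely many orbits, which we may take to be homogeneous. Let $p_0$ bound their widths and $D$ their ordinary degrees. An element of degree $\alpha$ is a combination of generators of degree $\le\alpha$. If $\alpha$ is supported in $\{1,\dots,p\}$, so are these generators. ∎
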